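\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calC}{\mathcal C}
\newcommand{\calM}{\mathcal M}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ad}{{\rm ad}}
\newcommand{\el}{{\rm ell}}

\title[The fundamental lemma for parahoric Hecke algebras]{The fundamental lemma for parahoric Hecke algebras \\ of ramified and non-quasi-split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, not assumed quasi-split or tamely ramified, and let $H$ be an endoscopic group of $G$. We compute the transfer to $H$ of Iwahori-bi-invariant functions on $G$, in every residue characteristic. For the center of a parahoric Hecke algebra inside a special one of largest volume, the answer is a sum of central parahoric functions on certain inner forms of $H$. For the whole Iwahori--Hecke algebra we give a formula on Bernstein's commutative subalgebra, and we prove that this subalgebra spans the relevant cocenter. Two families of data are exceptional, and for these we reduce the problem to three series of groups of type $A$.
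\end{abstract}

\maketitle

\section{Introduction}

The fundamental lemma is the local identity by which Hecke eigenvalues on a reductive group are compared with those on its endoscopic groups. We first recall it in the unramified setting. Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be an unramified group over $F$, and let $H$ be an unramified endoscopic group. Under the Satake isomorphism, restriction of invariant functions from ${}^LG$ to ${}^LH$ becomes a homomorphism $b$ between hyperspecial Hecke algebras. The lemma asserts that $f$ and $b(f)$ have matching orbital integrals (\cite{Ngo}, \cite{Hal}).

Now let $G$ be any connected reductive group over $F$. Let $M$ be a minimal Levi subgroup, $W$ the relative Weyl group, and $\Lambda_M$ the quotient of $M(F)$ by its parahoric subgroup. For a special maximal parahoric subgroup $K$, Haines and Rostami \cite{HRo} proved a Satake isomorphism
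\[
\calH_K\ \widetilde\to\ \C[\Lambda_M]^W,\qquad f\mapsto f^\vee .
\]
For any parahoric subgroup $J$, the center $Z(\calH_J)$ is likewise isomorphic to $\C[\Lambda_M]^W$ (\cite{H14}, Appendix). The test functions for Shimura varieties with parahoric level lie in such centers, so one would like to know their endoscopic transfers. The unramified answer cannot persist. For instance, if $G$ is not quasi-split, a transfer to its quasi-split form has zero stable orbital integrals on the maximally split torus, and a nonzero spherical function does not. We shall see that the transfer is spherical on \emph{inner forms} of $H$, and that several inner forms may be needed at once.

Fix an endoscopic group $H$ and a transfer factor $\Delta$, and write $f^H$ for the transfer of $f$. We say that a Levi subgroup $M'$ of $H$ is \emph{of type $M$} if it corresponds to $M$ and is the quasi-split inner form of $M$. Let $\calM$ be the set of conjugacy classes of such subgroups. Each $M'\in\calM$ determines an inner form $H'$ of $H$ with minimal Levi subgroup $M$ and relative Weyl group $W'\subset W$. The restriction of $\Delta$ to $M'\times M$ is a constant $\epsilon$ times a character $\eta$ of $M(F)$. (See section \ref{hom_sec}. We omit the dependence on $M'$ from the notation.) We use two hypotheses.
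\begin{enumerate}
\item[(H1)] No simple factor of $G_{\rm sc}$ is a Weil restriction of a ramified group $SU_{2n+1}$.
\item[(H2)] $\Delta(\gamma',\gamma)$ is unchanged when $\gamma$ is conjugated by $G_\ad(F)$.
\end{enumerate}
Hypothesis (H2) holds whenever $\calM\neq\emptyset$, and it holds for every $H$ if $G(F)\to G_\ad(F)$ is onto. Under (H1) we have $\eta=\omega\eta_0$, where $\omega$ extends to a character of $H'(F)$ and $\eta_0$ is a $W'$-invariant character of $\Lambda_M$.

Call $K$ \emph{standard} if it has the largest volume among special maximal parahoric subgroups (see \ref{groups_subsec}). Fix standard $K\subset G(F)$ and $K'\subset H'(F)$. Let $J\subset K$ be a semi-standard parahoric subgroup, with Weyl group $W_J$. For $w\in W$ let $J'_w\subset K'$ be a parahoric subgroup with Weyl group $W'\cap wW_Jw^{-1}$, and define a homomorphism
\[
b_{M',w}:Z(\calH_J)\to Z(\calH_{J'_w}(H'))\quad\text{by}\quad b_{M',w}(z)^\vee=\eta_0\cdot z^\vee .
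\]
Our first result is the following.

\begin{theorem}\label{FL_thm}
Assume {\rm (H1)} and {\rm (H2)}. For every $z\in Z(\calH_J)$,
\[
z^H=\sum_{M'\in\calM}\epsilon\sum_{w\in W'\backslash W/W_J}\bigl(\omega\cdot b_{M',w}(z)\bigr)^H .
\]
On the right, the superscript $H$ denotes transfer from $H'$ to its quasi-split form $H$.
\end{theorem}

When $J=K$ is hyperspecial this is the usual fundamental lemma. When $G$ splits over an unramified extension and $p$ is large, the transfer of the unit element of $\calH_J$ can be obtained from the work of Kazhdan and Varshavsky \cite{KV}. The base change analogue for unramified groups is due to Haines \cite{H09}. Theorem \ref{FL_thm} places no condition on $p$, and it allows $G$ to be non-quasi-split and wildly ramified.

To reach the remaining parahoric subgroups we treat the whole Iwahori--Hecke algebra $\calH_I$. For $\phi\in\C[\Lambda_M]$ let $B_\phi$ be the corresponding element of Bernstein's commutative subalgebra of $\calH_I$ (\cite{Ros}). It depends on a minimal parabolic subgroup $P$. Choose such a subgroup $P'$ in $H'$ as well, and let $W^{M'}\subset W$ consist of the $w$ which carry the positive chamber of $P$ into that of $P'$.

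\begin{theorem}\label{Iw_thm}
Assume {\rm (H1)} and {\rm (H2)}. For every $f\in\calH_I$ there is $\phi\in\C[\Lambda_M]$, independent of $H$, such that
\[
f^H=\sum_{M'\in\calM}\epsilon\,\bigl(\omega\cdot B^{H'}_{\phi'}\bigr)^H,\qquad \phi'=\eta_0\sum_{w\in W^{M'}}w\phi .
\]
For $f=B_\phi$ one may take $\phi$ itself.
\end{theorem}

The main step is a statement about the cocenter of $\calH_I$, which does not involve endoscopy.

\begin{theorem}\label{span_thm}
Assume {\rm (H1)}. The cocenter of $\calH_I$ is spanned by the $B_\phi$ together with the differences $f-{}^gf$, $g\in G_\ad(F)$. In particular, if $G$ is adjoint, every element of $\calH_I$ is congruent to some $B_\phi$ modulo commutators.
\end{theorem}

Thus the element $\phi$ in Theorem \ref{Iw_thm} is found by a computation inside an affine Hecke algebra. Theorem \ref{span_thm} implies that, for adjoint $G$, the Jacquet modules of the irreducible Iwahori-spherical representations are linearly independent. For graded Hecke algebras with equal parameters, that independence is a theorem of Evens and Mirkovi\'c \cite{EM}.

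Two limitations should be stated. If $J$ lies in no standard special parahoric subgroup, we prove that $\phi$ exists but give no closed formula for it. If (H1) or (H2) fails, we obtain only a reduction to certain elliptic characters of $SL_n(D)$, $SU_3$ and $SU_4$ (section \ref{rem_sec}).

We use the existence of transfer and Arthur's spectral transfer theorem, so we give no new proof of Ng\^o's theorem. Several ideas come from earlier work. The use of functions supported on contracting elements is Labesse's \cite{Lab}, and that of temperedness of compact traces is Clozel's \cite{Cl90}. The role of elliptic $R$-groups is as in \cite{Hal} and \cite{LMW}. Proposition \ref{Jac_prop} is the transpose of a theorem of Hiraga \cite{Hi}.

\section{Notation}

\subsection{Groups}\label{groups_subsec}
Levi and parabolic subgroups are defined over $F$. Let $A$ be the maximal split torus in the center of $M$. Parabolic subgroups $Q=LU$ containing $P$, with $L\supseteq M$, are called standard. Write $A_G$ for the split center of $G$ and $\varpi$ for a uniformizer. Characters of $\Lambda_M$ are called weakly unramified.

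The group $Z(L)/Z(G)$ is an induced torus, so $(L/Z(G))(F)\to L_\ad(F)$ is onto. By the Bruhat decomposition, $(L/Z(G))(F)$ is generated by $(M/Z(G))(F)$ and the image of $L(F)$.

Let $\Sigma$ be the reduced root system for which the affine Weyl group of $G_{\rm sc}(F)$ is $Q^\vee\rtimes W$, with $Q^\vee$ the coroot lattice of $\Sigma$. We view $Q^\vee$ inside $\Lambda_M$. The walls parallel to $\alpha\in\Sigma$ carry alternately two Hecke parameters $q_\alpha,q'_\alpha$, which may coincide. Given a special vertex, let $q_\alpha$ belong to the wall through it. The vertex and its parahoric subgroup $K$ are \emph{standard} if $q_\alpha\ge q_\alpha'$ for all $\alpha$. Unequal parameters occur only for diagrams of type $\widetilde C_n$, $n\geq1$, whose two ends are special, so standard vertices exist. If $K$ is standard, so is $K\cap L$ (cf.~\cite{HRo}, \S4).

\subsection{Cocenters}
We regard test functions as measures. Let $\calI(G)$ be the space of test functions modulo commutators. Its elements are separated by regular orbital integrals, and also by characters \cite{Kaz}. Orbital integrals are always normalized by $|D_G|^{1/2}$.

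Let $i_Q$ and $r_Q$ be normalized induction and the normalized Jacquet functor. By \cite{BDK} they have transposes
\[
\calI(G)\to\calI(L),\ f\mapsto f_L,\qquad\qquad \iota_Q:\calI(L)\to\calI(G).
\]
The irreducible representations with Iwahori-fixed vectors are the subquotients of the $i_P\chi$ with $\chi$ weakly unramified. They fill out a finite union of Bernstein components. The corresponding summand $\calI(G)^\circ$ of $\calI(G)$ is the cocenter of $\calH_I$. It is a finitely generated module over $\calZ=Z(\calH_I)$. The map $\iota_Q$ respects the summands $\calI^\circ$ and their complements, and is $\calZ$-linear on $\calI(L)^\circ$. We have $\calI(M)^\circ=\C[\Lambda_M]$ and $B_\phi=\iota_P(\phi)$. For $f\in\calH_K$, the class $f_L$ is represented in $\calH_{K\cap L}(L)$, and $f_M=f^\vee$ (\cite{HRo}, \S12).

Call $l\in L(F)$ \emph{contracting} if all eigenvalues of ${\rm Ad}(l)$ on ${\rm Lie}\,U$ have absolute value less than $1$. Contracting elements which are conjugate in $G(F)$ are conjugate in $L(F)$. Casselman's character formula \cite{Ca77} and Weyl's integration formula give the following.

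\begin{lemma}\label{contr_lem}
Suppose $\varphi\in\calI(L)$ is supported on contracting elements. At contracting elements of $L(F)$, the regular orbital integrals of $\iota_Q\varphi$ equal those of $\varphi$. They vanish on classes containing no such element.
\end{lemma}

Let $G_c\subset G(F)$ be the open and closed set of elements which are compact modulo the center. A regular class outside $G_c$ meets the contracting part of $L_c$ for a unique proper standard $Q$. Hence, as in \cite{Cl89},
\begin{equation}\label{clozel}
f-1_{G_c}f\ \in\ \sum_{Q\neq G}\iota_Q\,\calI(L)\qquad\text{for all } f\in\calI(G).
\end{equation}

\subsection{Tempered characters}
We follow \cite{Ar93}. The space of tempered virtual characters has a basis $\Theta_\tau$. Here $\tau$ consists of a Levi subgroup, a discrete series representation of it, and an element $r$ of the $R$-group; and $\Theta_\tau$ is the trace on the induced representation twisted by the intertwining operator of $r$. If $r$ fixes no non-central direction, $\tau$ is \emph{elliptic}. Otherwise $\Theta_\tau$ is properly induced. Let $D_\el(G)$ be the span of the elliptic $\Theta_\tau$.

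We call $\tau$ \emph{principal} if $\tau=(M,\chi,r)$ with $\chi$ unitary and weakly unramified. The $R$-group then consists of the elements of $W$ fixing $\chi$ and preserving the positive roots in the set $\Sigma_\chi$ of roots whose Plancherel factor vanishes at $\chi$. By Macdonald's formula for the $c$-function (\cite{Ca80}, 3.1),
\begin{equation}\label{Sigma_chi}
\alpha\in\Sigma_\chi\iff \chi(\alpha^\vee)=1,\ \text{ or }\ \chi(\alpha^\vee)=-1\text{ and }q_\alpha\ne q'_\alpha .
\end{equation}

\subsection{Endoscopy}\label{endo_subsec}
We assume that the endoscopic datum is given by a semisimple $s\in\widehat G$ and a bounded embedding $\xi:{}^LH\to{}^LG$. Passing to a $z$-extension of $G$ always achieves this. We do not assume $H$ elliptic. The factor $\Delta$ is that of \cite{LS}, without $\Delta_{IV}$. A transfer $f^H$ exists for every $f$ (\cite{Wa}, \cite{Ngo}), and identities between transfers mean equality of stable orbital integrals. Transfer from an inner form of $H$ is taken with transfer factor $1$.

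A Levi subgroup $L'$ of $H$ is an elliptic endoscopic group of a Levi subgroup of the quasi-split form of $G$. If that subgroup comes from $L\subset G$, we say that $L'$ corresponds to $L$. Then $\Delta$ restricts to a transfer factor for $(L,L')$, and
\begin{equation}\label{descent}
(f^H)_{L'}=(f_L)^{L'}.
\end{equation}
If $L'$ corresponds to no Levi subgroup of $G$, then $(f^H)_{L'}=0$. Hypothesis (H2) passes to $(L,L')$, by \ref{groups_subsec}. We need two theorems of Arthur (\cite{Ar96}, Theorems 6.1 and 6.2; see \cite{MW}, XI).
\begin{enumerate}
\item[(A1)] Stable orbital integrals on $H$ are separated by the characters induced from stable elements of $D_\el(L')$, as $L'$ varies.
\item[(A2)] If $S\in D_\el(L')$ is stable and $L'$ corresponds to $L$, then $\varphi\mapsto S(\varphi^{L'})$ lies in $D_\el(L)$.
\end{enumerate}

\section{The cocenter: reduction to the key lemma}

Let $\calC(G)\subset\calI(G)^\circ$ consist of the elements annihilated by all properly induced characters and by all non-principal elliptic $\Theta_\tau$. It is a $\calZ$-submodule, and $\calC(M)=\C[\Lambda_M]$.

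\begin{lemma}\label{key_lem}
\begin{enumerate}
\item[(I)] Let $T\ne0$ be a linear form on $\calI(G)^\circ$ which is an eigenvector for $\calZ$ and vanishes on $\iota_Q\calI(L)^\circ$ for all $Q\ne G$. After a twist by a positive unramified character, $T$ is a finite combination of principal $\Theta_\tau$, and its component $T_\el$ in $D_\el(G)$ is nonzero.
\item[(II)] If $G$ has an elliptic principal $\tau$, then each isotropic simple factor of $G_{\rm sc}$ is a Weil restriction of one of the following: $SL_n(D)$ with $D$ a division algebra; the non-quasi-split $SU_4$ of an unramified quadratic extension; a ramified $SU_3$.
\item[(III)] Suppose $G\neq M$ and $G$ satisfies {\rm (H1)}. Then no nonzero combination of elliptic principal $\Theta_\tau$ is invariant under $G_\ad(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{span_thm}, granting the lemma]
We use induction on the semisimple rank. The case $G=M$ is trivial, and (H1) passes to Levi subgroups. Let $G\ne M$, and let $N$ be the quotient of $\calI(G)^\circ$ by the $f-{}^gf$ and by the images of all $\iota_Q$ with $Q\neq G$. This is a finitely generated $\calZ$-module. If $N\neq0$, then $N/\mathfrak mN\ne0$ for some maximal ideal $\mathfrak m$. We obtain a form $T$ as in (I) which is invariant under $G_\ad(F)$. Then $T_\el$ is nonzero and invariant, which contradicts (III). Thus $N=0$.

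Now apply the induction hypothesis to each $L\ne G$. The maps $\iota_Q$ are transitive and commute with conjugation by $(M/Z(G))(F)$. By \ref{groups_subsec}, this group accounts for the whole action of $L_\ad(F)$ on $\calI(L)$. The theorem follows.
\end{proof}

The same argument gives a statement free of hypotheses.

\begin{prop}\label{span_gen}
For every $G$ we have $\calI(G)^\circ=\sum_Q\iota_Q\,\calC(L)$, the sum being over all standard $Q$. Only Levi subgroups as in Lemma \ref{key_lem}(II) contribute.
\end{prop}

\begin{proof}
Take for $N$ the quotient of $\calI(G)^\circ$ by $\calC(G)$ and the images of the $\iota_Q$, $Q\ne G$. If $N\neq0$ we get $T$ as in (I) vanishing on $\calC(G)$. But $T_\el\ne0$, and by the trace Paley--Wiener theorem every elliptic principal $\Theta_\tau$ has a pseudo-coefficient in $\calC(G)$. This is a contradiction. Conclude by induction.
\end{proof}

The next two sections prove Lemma \ref{key_lem}.

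\section{Elliptic characters in the principal series}

\subsection{Proof of (II)}
Let $\tau=(M,\chi,r)$ be elliptic and principal. The element $r$ fixes the sum of the positive roots in $\Sigma_\chi$, so $\Sigma_\chi=\emptyset$. Write $\chi|_{Q^\vee}=e^{2\pi ix}$ with $x\in{\rm Hom}(Q^\vee,\mathbb R)$. By (\ref{Sigma_chi}), $x$ lies in an open alcove of the arrangement of hyperplanes $\alpha^\vee\in\mathbb Z$.

Since $r\chi=\chi$, the affine map $y\mapsto r(y-x)+x$ preserves the arrangement, hence this alcove. The alcove is a product of simplices, each of which is preserved. The map has $x$ as its only fixed point, and the barycenter of any orbit of vertices is fixed. So it permutes the vertices of each simplex transitively. All vertices are therefore special. Thus each component of $\Sigma$ has type $A_{n-1}$, the element $r$ acts on it as an $n$-cycle, and $x$ is the barycenter. If $n=2$, then $\chi(\alpha^\vee)=-1$, and (\ref{Sigma_chi}) forces $q_\alpha=q'_\alpha$.

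We now use the classification \cite{Tits}. An absolutely simple simply connected group with relative root system $A_{n-1}$, $n\ge3$, is $SL_n(D)$. In relative rank one, Frobenius has two orbits on the absolute local Dynkin diagram. The parameter of an orbit is $q^d$, where $q$ is the order of the residue field and $d$ is the length of the longest element in the Weyl group of the orbit. The possibilities are these.
\[
\begin{array}{l|c}
\text{diagram and action of Frobenius}&\text{exponents }d\\ \hline
\text{two vertices, trivial action}&1,1\\
\text{cycle of length }2e,\text{ rotation}&e,e\\
\text{cycle of length }3,\text{ reflection}&1,3\\
\text{cycle of length }4,\text{ reflection without fixed vertex}&3,3\\
\text{chain of three vertices, flip}&1,2\\
\text{chain of four vertices, flip}&2,3\\
\widetilde D_4,\text{ order }4&1,4\\
\widetilde D_5,\text{ order }4&3,4
\end{array}
\]
The exponents are equal in the first, second and fourth lines. These give $SL_2$ and the ramified $SU_3$, the groups $SL_2(D)$, and the non-quasi-split unramified $SU_4$. This proves (II).

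\subsection{Proof of (III)}
Let $\tau=(M,\chi,r)$ be elliptic and principal. Represent $r$ by $n_r\in G_{\rm sc}(F)$. Since $\Sigma_\chi=\emptyset$, the standard intertwining operator $J(n_r)$ is holomorphic and invertible on $i_P\chi$. So $\Theta_\tau$ is a nonzero multiple of $f\mapsto{\rm tr}\bigl(J(n_r)\,i_P\chi(f)\bigr)$.

An element $m\in(M/Z(G))(F)$ preserves $M$, $P$ and $\chi$. It sends $n_r$ to $n_ry$, where $y$ lies in the preimage of $M$ in $G_{\rm sc}$. By transport of structure it multiplies $\Theta_\tau$ by $c\,\chi(y)^{\pm1}$ with $c>0$. Its action has finite order, so $c=1$. Thus each $\Theta_\tau$ is an eigenvector for $G_\ad(F)$. It remains to find $m$ with $\chi(y)\ne1$.

By (II) and (H1), $G_{\rm sc}$ has an isotropic factor which comes from $SL_n(D)$ or from $SU_4$. Take $m$ in the adjoint group of this factor, acting on the apartment as translation by the first fundamental coweight $\mu$ of $\Sigma$. For $SL_n(D)$ take ${\rm diag}(\Pi,1,\dots,1)$, with $\Pi$ a uniformizer of $D$. For $SU_4$ take a similitude of odd valuation, which interchanges the two types of vertices. The class of $y$ in $Q^\vee$ is $r^{-1}\mu-\mu$. This is a coroot, because $r$ is an $n$-cycle. Since $\Sigma_\chi=\emptyset$, we get $\chi(y)\ne1$. \qed

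\section{End of the proof of the key lemma}

We prove (I). Extend $T$ by zero on the other Bernstein summands of $\calI(G)$. Then $T\circ\iota_Q=0$ for $Q\ne G$, so by (\ref{clozel}) the invariant distribution $T$ is supported on $G_c$. It transforms under $A_G(F)$ by a character $\zeta$. After a twist we may assume $\zeta$ unitary.

\subsection{$T$ is a tempered virtual character}
Consider the invariant distributions supported on $G_c$ with central character $\zeta$. By Howe's conjecture \cite{Cl89}, their restrictions to $\calH_I$ form a finite-dimensional space. By density of orbital integrals, $T|_{\calH_I}$ is then a finite combination of regular orbital integrals, averaged over $A_G(F)$ against $\zeta$. Arthur's Fourier expansion (\cite{Ar94}, Theorem 4.1) writes each of these as an integral of the $\Theta_\tau$ against smooth densities on compact families. Only finitely many families meet $\calH_I$. Hence there is a finite complex measure $\mu$ on a compact space of tempered $\tau$ such that
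\[
T(f)=\int\Theta_\tau(f)\,d\mu(\tau),\qquad f\in\calH_I .
\]

Let $z_1,\dots,z_k$ generate the maximal ideal $\mathfrak m\subset\calZ$ which kills $T$. Put $z=1-c\sum_j z_j^*z_j$ with $c>0$ small. On our compact space $z$ takes values in $[0,1]$, and the value $1$ occurs only for the finitely many $\tau$ killed by $\mathfrak m$. We have $T(z^nf)=T(f)$ for all $n$. Letting $n\to\infty$, we see that $T$ is a finite combination of irreducible tempered characters.

\subsection{Its constituents lie in the unitary principal series}
All proper Jacquet modules of $T$ vanish. So the Aubert involution
\[
{\bf D}=\sum_Q(-1)^{\dim A_L}\,i_Qr_Q
\]
satisfies ${\bf D}T=\pm T$. This involution permutes the irreducible characters up to sign, and $r_P\circ{\bf D}=\pm w_0\circ r_P$, where $w_0$ is the longest element of $W$ (\cite{Au}, 1.7 and 3.9).

Let $\pi$ occur in $T$. Then $\pi$ and $\pm{\bf D}\pi$ are both tempered. If $\chi$ occurs in $r_P\pi$, Casselman's criterion puts the real parts of both $\chi$ and $w_0\chi$ in the closed cone spanned by the positive roots. As $w_0$ carries this cone to its negative, $\chi$ is unitary. Thus $\pi$ is a constituent of a unitary $i_P\chi$, and $T$ is a combination of principal $\Theta_\tau$.

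Finally, by \cite{BDK}, 5.5, there is an operator of the form $1+\sum_{Q\ne G}c_Q\,i_Qr_Q$ which kills every properly induced character. It fixes $T$. So $T$ is not a combination of properly induced characters, and $T_\el\neq0$. This completes the proof of Lemma \ref{key_lem}, and with it that of Theorem \ref{span_thm}. \qed

\section{Transfer and Jacquet functors}

Let $\nu\in X_*(A)$. Let $Q=LU$ be the parabolic subgroup it defines, so that $L$ centralizes $\nu$ and $\nu(\varpi)$ is contracting. Let $\mathcal N(\nu)$ be the set of $H(F)$-conjugacy classes of $F$-rational cocharacters $u$ of $H$ whose geometric class maps to that of $\nu$. Each $u$ defines a parabolic subgroup $Q_u$ of $H$. Its Levi factor $L_u$ is an endoscopic group of $L$, not necessarily elliptic, and $\Delta$ restricts to a transfer factor for $(L,L_u)$.

\begin{prop}\label{Jac_prop}
Let $\varphi\in\calI(L)$, and let $\psi_u\in\calI(L_u)$ be any transfer of $\varphi$. Then
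\[
(\iota_Q\varphi)^H=\sum_{u\in\mathcal N(\nu)}\iota_{Q_u}\psi_u .
\]
\end{prop}

\begin{proof}
Let $\varphi_k$ be the translate of $\varphi$ by $\nu(\varpi)^k$. The transfer factor changes by a character under central translation (\cite{LS}, 4.4). So $\varphi_k$ has the transfer $\psi_{u,k}$, which is $c_u^k$ times the translate of $\psi_u$ by $u(\varpi)^k$, for some constant $c_u$.

Let $k$ be large, and let $\gamma'\in H(F)$ be strongly $G$-regular, with centralizer $T'$. There is at most one cocharacter $u$ of $T'$ in the geometric class of $\nu$ such that $|\alpha(\gamma')|<1$ for all roots $\alpha$ of $G$ with $\langle\alpha,u\rangle>0$. By uniqueness it is $F$-rational.

If there is no such $u$, both sides of the formula for $\varphi_k$ vanish at $\gamma'$, by Lemma \ref{contr_lem}. If there is one, only its class contributes on the right, and the contribution is the stable orbital integral of $\psi_{u,k}$ at $\gamma'$. On the left, the classes of $G(F)$ matching $\gamma'$ are in bijection with the classes of $L(F)$ matching $\gamma'\in L_u(F)$, and the latter are contracting. By Lemma \ref{contr_lem} again, the formula holds for $\varphi_k$ with $k$ large.

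Now evaluate both sides on a stable tempered character of $H$. By (A2) its transfer to $G$ is a virtual character. Jacquet modules have finite length, so each side is a finite combination of exponential functions of $k\in\mathbb Z$. The two sides agree for large $k$, hence for $k=0$. Apply (A1).
\end{proof}

If $G$ is an inner form of $H$, then $\mathcal N(\nu)$ has one element. In that case the proposition says that $\iota$ commutes with transfer.

\section{The transfer homomorphisms}\label{hom_sec}

\subsection{The inner form attached to a Levi subgroup of type $M$}
Let $M'\in\calM$. After conjugating the endoscopic datum, we may assume that $s\in Z(\widehat M)$, that $\xi$ is the identity on $\widehat{M'}=\widehat M$, and that
\[
\xi(1\rtimes x)=a(x)\rtimes x\qquad(x\in W_F)
\]
for a cocycle $a$ with values in $Z(\widehat M)$. We give $\widehat H$ the Borel subgroup induced from that of $\widehat G$. The Galois actions on the maximal torus $\widehat T$ defined by $G$ and by $H$ then coincide.

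This identifies $M'$ with the quasi-split form of $M$. The group $G$ is obtained from its quasi-split form by twisting with a cocycle valued in $M'/Z(G)$. Since $Z(G)\subset Z(H)$, the same cocycle twists $H$ into an inner form $H'$. This form contains $M$ as a Levi subgroup, and $M$ is minimal because it is anisotropic modulo its center. The Levi subgroups of $H$ which correspond to Levi subgroups of $H'$ are those containing a conjugate of $M'$. The absolute Weyl group of $H$ lies in that of $G$, and this gives $W'\subset W$.

For stably conjugate $\gamma'\in M'(F)$ and $\gamma\in M(F)$, the definition of $\Delta$ gives
\begin{equation}\label{Delta_M}
\Delta(\gamma',\gamma)=\epsilon\,\eta(\gamma).
\end{equation}
Here $\epsilon$ is a constant, and $\eta$ is the character attached to $a^{\pm1}$, the sign depending on conventions. Conjugation of $\gamma$ by $G_\ad(F)$ always multiplies $\Delta$ by a character (\cite{MW}, I.2.7). By (\ref{Delta_M}) and \ref{groups_subsec} this character is trivial. Thus $\calM\neq\emptyset$ implies (H2).

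\begin{lemma}\label{M_lem}
Let $\phi\in\C[\Lambda_M]$, and let $L'$ be an endoscopic group of $M$ obtained by descent from $H$. If $L'$ is of type $M$, then $\phi^{L'}$ is the stable transfer of $\epsilon\eta\phi$. Otherwise $\phi^{L'}=0$.
\end{lemma}

\begin{proof}
The first assertion is (\ref{Delta_M}). All maximal tori of $M$ are elliptic, so the transfer to a non-elliptic $L'$ is zero. The function $\phi$ factors through the Kottwitz homomorphism, so its orbital integrals are constant on stable classes. If $L'$ is elliptic and not of type $M$, then $\Delta$ varies on the classes within a stable class by a nontrivial character, and the sum vanishes.
\end{proof}

\subsection{The character $\eta$}

\begin{lemma}\label{eta_lem}
The character $\eta$ is $W'$-invariant. If $G$ satisfies {\rm (H1)}, then so does $H'$, and $\eta=\omega\eta_0$ with $\omega$ the restriction of a character of $H'(F)$ and $\eta_0$ weakly unramified.
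\end{lemma}

\begin{proof}
Let $f\in\calH_K$. By (\ref{descent}) and Lemma \ref{M_lem}, the function $\epsilon\eta f^\vee$ gives the constant term of $f^H$ along $M'$. It is therefore $W'$-invariant. By the Satake isomorphism, $f^\vee$ can be the characteristic function of any $W$-orbit in $\Lambda_M$. Hence $\eta$ is $W'$-invariant.

We use a theorem of Steinberg on pinned automorphisms $\theta$ of $\widehat G$ (\cite{KS}, 1.3). Suppose that $\theta$ acts trivially on every component of type $A_{2n}$ which it preserves. Then $\theta$ does not interchange two roots whose sum is a root, and it acts trivially on the root space of any root it fixes. Hypothesis (H1) says that every element of the inertia group $I_F$ is such a $\theta$. In particular, no element of $I_F$ interchanges two adjacent simple roots of $\widehat H$. So $H'$ satisfies (H1).

Let $\Delta'$ be the set of simple roots of $\widehat H$ which are not roots of $\widehat M$. Then $Z(\widehat M)/Z(\widehat H)=(\C^\times)^{\Delta'}$. Let $\bar a$ be the image of $a$ in this group. The elements $a(x)\rtimes x$ preserve a pinning of $\widehat H$. If $x\in I_F$ fixes $\beta\in\Delta'$, then $1\rtimes x$ acts trivially on the root space of $\beta$, and so $\beta(a(x))=1$. By Shapiro's lemma $\bar a|_{I_F}$ is a coboundary. Changing $a$ within its class, we may assume $\bar a|_{I_F}=1$.

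The value of $\bar a$ at a Frobenius element lies in $((\C^\times)^{\Delta'})^{I_F}$. This group is connected, so the value lifts to $Z(\widehat M)^{I_F}$. The lift defines an unramified cocycle $a_0$, and $a/a_0$ takes values in $Z(\widehat H)$. The cocycles $a_0$ and $a/a_0$ give $\eta_0$ and $\omega$.
\end{proof}

The character $\omega$ is $W'$-invariant, and hence so is $\eta_0$. Multiplication by $\eta_0$ is therefore an algebra homomorphism $\C[\Lambda_M]^W\to\C[\Lambda_M]^{W'}$. This justifies the definition of $b_{M',w}$ in the introduction.

\section{Proof of the fundamental lemma}

In this section we assume (H1) and (H2).

\subsection{Special maximal parahoric subgroups}

\begin{lemma}\label{van_lem}
Let $K$ be standard, $f\in\calH_K$, and $L\neq M$. If $\Theta\in D_\el(L)$ is invariant under $L_\ad(F)$, then $\Theta(f_L)=0$.
\end{lemma}

\begin{proof}
The class $f_L$ is represented in $\calH_{K\cap L}(L)$, and $K\cap L$ is standard. In the standard case Macdonald's Plancherel measure is supported on unitary characters (\cite{Mac}, (5.1.2)). So a tempered representation of $L(F)$ with $K\cap L$-fixed vectors is a constituent of a unitary principal series. (Macdonald treats simply connected groups, and the general statement follows by restriction to $L_{\rm sc}$.) Hence $\Theta_\tau(f_L)=0$ unless $\tau$ is principal. The principal part of $\Theta$ is again invariant under $L_\ad(F)$, so it is zero by Lemma \ref{key_lem}(III).
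\end{proof}

We prove Theorem \ref{FL_thm} for $J=K$. For $f\in\calH_K$ and $M'\in\calM$, let $f_{M'}'\in\calH_{K'}(H')$ have Satake transform $\eta_0f^\vee$. We must show that
\begin{equation}\label{special}
f^H=\sum_{M'\in\calM}\epsilon\,(\omega f'_{M'})^H .
\end{equation}
By (A1) it suffices to compare the two sides on the character induced from a stable $S\in D_\el(L')$, for each Levi subgroup $L'$ of $H$.

Consider the left side. It is zero if $L'$ corresponds to no Levi subgroup of $G$. Suppose $L'$ corresponds to $L\ne M$. By (A2) and (H2), $S$ transfers to an element of $D_\el(L)$ invariant under $L_\ad(F)$. So the value is zero, by (\ref{descent}) and Lemma \ref{van_lem}. Suppose $L'$ corresponds to $M$. By Lemma \ref{M_lem} the value is zero unless $L'$ is conjugate to some $M'\in\calM$, and then it is $S((\epsilon\eta f^\vee)^{M'})$.

Now apply the same reasoning to the pair $(H',H)$, which satisfies (H1) and (H2). Twisting by $\omega$ preserves $D_\el$ and invariance under the adjoint group, so Lemma \ref{van_lem} applies to $\omega f'_{M'}$. We find that the term of $M'$ on the right of (\ref{special}) gives zero unless $L'$ is conjugate to $M'$. In that case it gives $S((\epsilon\,\omega\eta_0f^\vee)^{M'})$. Since $\omega\eta_0=\eta$, this proves (\ref{special}).

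\subsection{Parahoric subgroups contained in $K$}
Choose $\nu\in X_*(A)$ with stabilizer $W_J$, and let $Q=LU$ be defined by $\nu$. For every smooth representation $\pi$, the natural map $\pi^J\to(r_Q\pi)^{K\cap L}$ is bijective (\cite{MP}, 6.7). Hence in $\calI(G)$
\begin{equation}\label{z_iota}
z=\iota_Q(f),\qquad\text{where } f\in\calH_{K\cap L}(L)\text{ and } f^\vee=z^\vee .
\end{equation}
By Proposition \ref{Jac_prop}, $z^H=\sum_u\iota_{Q_u}(f^{L_u})$. Each pair $(L,L_u)$ satisfies (H1) and (H2), so we may substitute (\ref{special}) for $f^{L_u}$. The result is a sum over the conjugacy classes of pairs $(u,M')$, with $M'\subset L_u$ of type $M$.

Fix $M'$, and identify its split center with $A$. The cocharacters $u$ which occur with $M'$ then form the orbit $W\nu$, and they are to be taken modulo $W'$. So they are indexed by $W'\backslash W/W_J$.

Let $u=w\nu$, and let $Q'_w=L'_wU'_w$ be the parabolic subgroup of $H'$ defined by $u$. The inner form of $L_u$ attached to $M'$ is $L'_w$. The restricted transfer factor has the same $\epsilon$ and $\eta$, and $z^\vee$ is $W$-invariant. The term of $(u,M')$ is therefore
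\[
\epsilon\,\iota_{Q_u}\bigl((\omega f'_w)^{L_u}\bigr),\qquad\text{where } f_w'\in\calH_{K'\cap L'_w}(L'_w)\text{ and } (f'_w)^\vee=\eta_0z^\vee .
\]
By Proposition \ref{Jac_prop} for $(H',H)$, this equals $\epsilon\,(\omega\,\iota_{Q'_w}f'_w)^H$. By (\ref{z_iota}) for $H'$, we have $\iota_{Q'_w}f'_w=b_{M',w}(z)$. This proves Theorem \ref{FL_thm}. \qed

\subsection{The Iwahori--Hecke algebra}
By (H2), the differences $f-{}^gf$ have zero transfer. By Theorem \ref{span_thm} it is therefore enough to treat $B_\phi=\iota_P\phi$. Apply Proposition \ref{Jac_prop} with $\nu$ regular and dominant. By Lemma \ref{M_lem}, only those $u$ contribute for which $L_u$ is of type $M$.

For a given $M'$, these $u$ are the $w\nu$ with $w\in W^{M'}$. We have $\iota_P\phi=\iota_{wPw^{-1}}(w\phi)$. So Lemma \ref{M_lem}, together with Proposition \ref{Jac_prop} for $(H',H)$, shows that the term of $w\nu$ is $\epsilon\,(\iota_{P'}(\eta\cdot w\phi))^H$. Summing gives
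\begin{equation}\label{Bern}
(B_\phi)^H=\sum_{M'\in\calM}\epsilon\,\Bigl(\iota_{P'}\bigl(\eta\sum_{w\in W^{M'}}w\phi\bigr)\Bigr)^H .
\end{equation}
Writing $\eta=\omega\eta_0$, we obtain Theorem \ref{Iw_thm}. \qed

\begin{cor}
Assume {\rm (H1)} and {\rm (H2)}. If $H$ has no Levi subgroup of type $M$, then every Iwahori-bi-invariant function on $G(F)$ has zero transfer to $H$.
\end{cor}

\begin{Remark}
Let $G$ be the non-split $SO_5$ and $H=SO_3\times SO_3$. Write $SO_3^{\rm an}$ for the anisotropic form. Then $M=GL_1\times SO_3^{\rm an}$, and $\calM$ has two elements. Theorem \ref{FL_thm} expresses the transfer of $f\in\calH_K$ through two spherical functions, one on $SO_3\times SO_3^{\rm an}$ and one on $SO_3^{\rm an}\times SO_3$. So more than one inner form of $H$ is already needed in this small case.
\end{Remark}

\section{The exceptional data}\label{rem_sec}

We now drop (H1) and (H2). Proposition \ref{Jac_prop} and formula (\ref{Bern}) were proved without them. Combining these with Proposition \ref{span_gen} gives the following.

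\begin{prop}
Let $G$ and $H$ be arbitrary. In $\calI(G)$, every $f\in\calH_I$ can be written as
\[
f=B_\phi+\sum_{Q\ne P}\iota_Q\varphi_L,\qquad\varphi_L\in\calC(L),
\]
where each isotropic simple factor of each $L_{\rm sc}$ is as in Lemma \ref{key_lem}(II). The transfer of $f$ is the sum of the right side of {\rm (\ref{Bern})} and the terms $\iota_{Q_u}(\varphi_L^{L_u})$.
\end{prop}

The functions $\varphi_L$ are combinations of pseudo-coefficients of elliptic principal characters. Thus the only further input needed, for any group and any parahoric level, is the endoscopic expansion of these characters for $SL_n(D)$, the ramified $SU_3$, and the non-quasi-split unramified $SU_4$. Character identities for the relevant groups are found in \cite{HS}, \cite{Rog} and \cite{KMSW}. We have not worked out the resulting constants.

\begin{thebibliography}{KMSW}
\small
\bibitem[Ar93]{Ar93} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).
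\bibitem[Ar94]{Ar94} J. Arthur, \emph{On the Fourier transforms of weighted orbital integrals}, J. reine angew. Math. 452 (1994).
\bibitem[Ar96]{Ar96} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
\bibitem[Au]{Au} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. AMS 347 (1995); erratum, 348 (1996).
\bibitem[BDK]{BDK} J. Bernstein, P. Deligne, D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[Ca77]{Ca77} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).
\bibitem[Ca80]{Ca80} W. Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).
\bibitem[Cl89]{Cl89} L. Clozel, \emph{Orbital integrals on $p$-adic groups: a proof of the Howe conjecture}, Ann. of Math. 129 (1989).
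\bibitem[Cl90]{Cl90} L. Clozel, \emph{The fundamental lemma for stable base change}, Duke Math. J. 61 (1990).
\bibitem[EM]{EM} S. Evens, I. Mirkovi\'c, \emph{Fourier transform and the Iwahori--Matsumoto involution}, Duke Math. J. 86 (1997).
\bibitem[H09]{H09} T. Haines, \emph{The base change fundamental lemma for central elements in parahoric Hecke algebras}, Duke Math. J. 149 (2009).
\bibitem[H14]{H14} T. Haines, \emph{The stable Bernstein center and test functions for Shimura varieties}, arXiv:1304.6293.
\bibitem[HRo]{HRo} T. Haines, S. Rostami, \emph{The Satake isomorphism for special maximal parahoric Hecke algebras}, Represent. Theory 14 (2010).
\bibitem[Hal]{Hal} T. Hales, \emph{On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. 47 (1995).
\bibitem[Hi]{Hi} K. Hiraga, \emph{On functoriality of Zelevinski involutions}, Compositio Math. 140 (2004).
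\bibitem[HS]{HS} K. Hiraga, H. Saito, \emph{On $L$-packets for inner forms of $SL_n$}, Mem. AMS 215 (2012).
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[Kaz]{Kaz} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[KV]{KV} D. Kazhdan, Y. Varshavsky, \emph{On endoscopic transfer of Deligne--Lusztig functions}, Duke Math. J. 161 (2012).
\bibitem[KS]{KS} R. Kottwitz, D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).
\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. 61 (1990).
\bibitem[LS]{LS} R. Langlands, D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[LMW]{LMW} B. Lemaire, C. M\oe glin, J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es}, Ann. Sci. ENS 51 (2018).
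\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316, 317 (2016).
\bibitem[MP]{MP} A. Moy, G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).
\bibitem[Ng]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Rog]{Rog} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies 123 (1990).
\bibitem[Ros]{Ros} S. Rostami, \emph{The Bernstein presentation for general connected reductive groups}, J. London Math. Soc. 91 (2015).
\bibitem[Tits]{Tits} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, part 1 (1979).
\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).
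\end{thebibliography}

\end{document}
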